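\documentclass[a4paper]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=2.8cm]{geometry}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand\C{\mathbb{C}}
\newcommand\R{\mathbb{R}}
\newcommand\N{\mathbb{N}}
\newcommand\E{\mathbb{E}}
\newcommand\PP{\mathbb{P}}
\newcommand\As[1]{\textbf{(#1)}}
\newcommand\ve{\varepsilon}
\newcommand\av[1]{\langle #1\rangle}
\newcommand\uu{\mathbf{u}}
\newcommand\vv{\mathbf{v}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{\textsf{Dynamical Universality for Non-Hermitian Random Matrices}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

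\begin{abstract}
We consider an $N\times N$ matrix whose entries are independent copies of a complex stochastic process, and follow its eigenvalues near a point inside the unit disk, on the length scale $N^{-1/2}$ and the time scale $N^{-1}$. We prove that the eigenvalue process has a limit and that this limit is universal: it depends neither on the distribution of the entries nor on the rule by which they evolve. When the entries are It\^o processes, the labeled trajectories converge in path space. The limit is the zero set of an explicit infinite determinant built from the Bessel random point field and independent Brownian motions. It is reversible, its equilibrium is the Ginibre random point field, and its particles are non-colliding conformal local martingales. In particular, it is not the Ginibre interacting Brownian motion. The proof rests on the fact that a microscopic shift of the spectral parameter has the same effect in law as the addition of an independent Gaussian matrix.

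\smallskip\noindent
\textbf{MSC:} 60B20, 60F17, 60G55.
\end{abstract}

{\small\tableofcontents}

\section{Introduction}\label{s:1}

The local statistics of a large random spectrum are expected to depend only on the symmetry class of the matrix. Kawamoto and Osada \cite{KO} formulated the corresponding principle for spectra that move in time. They attach a reversible gradient diffusion to the law of $N$ eigenvalues, and restrict it to a growing window. They then show that strong convergence of the equilibria, together with uniqueness for the limiting infinite-dimensional stochastic differential equation, implies convergence of the diffusions.

For Gaussian Hermitian matrices, the gradient diffusion is the actual motion of the eigenvalues when the entries perform Ornstein--Uhlenbeck processes. This is Dyson's observation \cite{Dy}; see \cite{AL,HXX} for recent results on its local limits. In the plane, the limit obtained in \cite{KO} is the Ginibre interacting Brownian motion of Osada \cite{Os},
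\begin{equation}\label{e:ibm}
dX^i=dB^i+\lim_{r\to\infty}\sum_{j\ne i,\ |X^i-X^j|<r}\frac{X^i-X^j}{|X^i-X^j|^2}\,dt\qquad(i\in\N).
\end{equation}
Its equilibrium is the Ginibre random point field $\mu_{\rm gin}$, the determinantal field with kernel $\pi^{-1}\exp(w\bar w'-|w|^2/2-|w'|^2/2)$ \cite{Gi}. Other temperatures are treated in \cite{OO}.

The eigenvalues of a non-Hermitian matrix with independently evolving entries do not follow a gradient diffusion, as is pointed out in \cite{BCF}. If the entries are complex Ornstein--Uhlenbeck processes of variance $1/N$, then
\begin{equation}\label{e:ou}
d\lambda_i=dM_i-\tfrac12\lambda_i\,dt,\qquad d\av{M_i,\overline{M_j}}=N^{-1}O_{ij}\,dt ,
\end{equation}
where the $M_i$ are local martingales and the $O_{ij}$ are the overlaps of left and right eigenvectors \cite{GW,BD}. There is no repulsive drift, and the system is not closed. Thus the Dirichlet form method of \cite{KO} does not apply, and two questions remain. Does the motion of the eigenvalues have a microscopic limit? If so, is the limit universal?

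At a fixed time, the answers are known. Tao and Vu \cite{TV15} proved convergence to $\mu_{\rm gin}$ under a four-moment condition, and Maltsev and Osman \cite{MO} removed this condition. Much less is known about the dynamics. Bourgade and Dubach \cite{BD} found the limit law of $O_{ii}$ for Gaussian matrices. It has size $N(1-|\lambda_i|^2)$, which identifies $1/N$ as the microscopic time scale. Bourgade, Cipolloni, and Huang \cite{BCH} proved Gaussian space-time fluctuations on macroscopic and mesoscopic scales. The dynamics of the spectral radius of the complex Ginibre ensemble are studied in \cite{SR}, and two-time correlations of the real eigenvalues of the real Gaussian evolution in \cite{TZ}. To our knowledge, the existence of a microscopic limit in the complex bulk has been open even for \eqref{e:ou} in equilibrium.

We answer both questions affirmatively. Let $d_1^2<d_2^2<\cdots$ be the points of the hard-edge Bessel random point field, normalized as in \eqref{e:bessel} below. Let $Y_{ij}$ be standard complex Gaussian variables and $B_{ij}$ standard complex Brownian motions, all independent of each other and of $(d_i)$. We set
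\begin{equation}\label{e:f}
f(w,\tau)=\lim_{k\to\infty}\det\Big[\delta_{ij}+\frac{B_{ij}(\tau)-wY_{ij}}{d_i}\Big]_{i,j=1}^k ,
\qquad
\Xi(\tau)=\sum_{w:\,f(w,\tau)=0}\delta_w .
\end{equation}
Let $\lambda_i(t)$ be the eigenvalues of a matrix whose entries are independent copies of $N^{-1/2}x(t)$. Under moment conditions on the process $x$, we prove that, for $|z|<1$,
\begin{equation}\label{e:informal}
\sum_{i=1}^N\delta_{\sqrt N(\lambda_i(t)-z)}\ \Big|_{\,t=\tau/((1-|z|^2)N)}\ \longrightarrow\ \Xi(\tau)
\end{equation}
in law as processes in $\tau$. The whole matrix evolves, and there is no window or boundary condition. The entries may be Ornstein--Uhlenbeck processes started from a non-Gaussian law, or Langevin diffusions in a non-quadratic potential, or discrete variables that are resampled at random times. Thus $\mu_{\rm gin}$ carries two different universal dynamics: \eqref{e:ibm} for Coulomb gases, and $\Xi$ for matrices with independent entries.

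We do not use static universality. The case of a single time in \eqref{e:informal} is therefore a new proof of the theorem of \cite{MO}, in the form of weak convergence of random point fields.

\smallskip
We now describe the idea of the proof. Suppose first that $X$ is a Ginibre matrix and $z=0$. By unitary invariance, the zeros of $\zeta\mapsto\det(X-\zeta)$ have the same law as those of $\det(X-\zeta U)$, where $U$ is an independent Haar unitary matrix. For $|\zeta|\sim N^{-1/2}$, only the smallest singular values of $X$ matter. On the corresponding singular vectors, $\sqrt N U$ looks like a Gaussian matrix. The time increments of $X$ also look Gaussian, and this leads to \eqref{e:f}.

For general entries and $z\ne0$, there is no such symmetry. We show that the identity matrix can nevertheless be replaced by an independent Gaussian matrix, with variance multiplied by $(1-|z|^2)^{-1}$ (Proposition~\ref{p:key}). We interpolate between the two. The derivative along the interpolation cancels because of an integration by parts along an infinitesimal left rotation of $X-z$, whose generator is built from the gradient of the observable. After the replacement, the space-time law depends on $X$ only through the singular values of the single matrix $X-z$. The problem has then become a static Hermitian one.

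The other tools are established ones. We use Girko's Hermitization \cite{Gir}, the local law of \cite{AEK,CES}, cumulant expansions \cite{KKP}, Green function comparison \cite{EYY,TV15}, and the contour integral method for Gaussian-divisible matrices \cite{Jo,BP}. The treatment of characteristic polynomials as random analytic functions is in the spirit of \cite{Kr,BCG}. We do not treat real matrices or the edge $|z|=1$.

In Section~\ref{s:2}, we fix notation and recall the local law. The main theorems are stated in Section~\ref{s:3}. We construct the limit in Section~\ref{s:4}, and prepare resolvent estimates in Section~\ref{s:5}. Section~\ref{s:6} contains the replacement of the spectral parameter, and Section~\ref{s:7} treats the smallest singular values. We prove the main theorems in Section~\ref{s:8} and give examples in Section~\ref{s:9}.

\section{Preliminaries}\label{s:2}

\subsection{Configurations and random point fields}

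Let $\mathfrak S$ be the space of locally finite sums of point masses on $\C$, with the vague topology. We write $\av{\mathfrak s,\varphi}=\int\varphi\,d\mathfrak s$. A standard complex Gaussian variable has density $\pi^{-1}e^{-|y|^2}$, and a standard complex Brownian motion has this law at time one. A continuous complex local martingale is \emph{conformal} if its square is also a local martingale. Such a process is a time change of planar Brownian motion. Hence it almost surely avoids any given point other than its starting point, and it cannot tend to infinity.

The sequence $0<d_1<d_2<\cdots$ in \eqref{e:f} is defined by requiring $\{d_i^2\}$ to be the determinantal random point field on $[0,\infty)$ with the Bessel kernel
\begin{equation}\label{e:bessel}
\mathcal K(x,y)=\int_0^1J_0(2\sqrt{xu})\,J_0(2\sqrt{yu})\,du .
\end{equation}
Because $\mathcal K(x,x)\le C(1+x)^{-1/2}$, we have $(1/d_i)_{i\in\N}\in\ell^2$ almost surely.

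\subsection{Hermitization and the local law}

For an $N\times N$ matrix $A$, let $\av A=N^{-1}\tr A$. For an $N\times N$ matrix $Z$ and $\eta>0$, we set
\begin{gather*}
P=\eta(ZZ^*+\eta^2)^{-1},\qquad Q=\eta(Z^*Z+\eta^2)^{-1},\qquad R=(Z^*Z+\eta^2)^{-1}Z^*,\\
L=\log\det(Z^*Z+\eta^2),\qquad
G=\begin{pmatrix}-i\eta&Z\\Z^*&-i\eta\end{pmatrix}^{-1}=\begin{pmatrix}iP&R^*\\R&iQ\end{pmatrix}.
\end{gather*}
We shall repeatedly use the identities
\begin{equation}\label{e:alg}
ZR=1-\eta P,\qquad RZ=1-\eta Q,\qquad ZQ=PZ=\eta R^*
\end{equation}
and the differentiation rules
\begin{equation}\label{e:diff}
\begin{aligned}
dL&=\tr(R\,dZ)+\tr(R^*dZ^*),& dR&=-R\,dZ\,R+Q\,dZ^*P,\\
dP&=-P\,dZ\,R-R^*dZ^*P,& dQ&=-R\,dZ\,Q-Q\,dZ^*R^* .
\end{aligned}
\end{equation}
The matrix $G$ is normal, and $|G|$ has the diagonal blocks $\hat P=(ZZ^*+\eta^2)^{-1/2}$ and $\hat Q=(Z^*Z+\eta^2)^{-1/2}$. The singular value decomposition shows that $\eta\im G(\eta)$ and $\eta|G(\eta)|$ increase with $\eta$. It also gives, for $\eta\le1$,
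\begin{equation}\label{e:abs}
\im G\le|G|\le C\Big(1+\int_\eta^1\im G(\eta')\frac{d\eta'}{\eta'}\Big),\qquad
R=\hat Q^{1/2}\,\mathsf U\,\hat P^{1/2}\ \text{ with }\|\mathsf U\|\le1 .
\end{equation}

We write $A\prec\Lambda$, or $A=O_\prec(\Lambda)$, if $\PP(|A|>N^\xi\Lambda)\le N^{-D}$ for all $\xi,D>0$ and all large $N$, uniformly in the parameters. We always have $\eta\ge N^{-2}$ when we use this notation. All moments of the variables concerned are then bounded by powers of $N$, so such bounds pass to expectations.

Let $X$ have independent entries with
\begin{equation}\label{e:iid}
\E X_{ab}=\E X_{ab}^2=0,\qquad \E|X_{ab}|^2=N^{-1},\qquad \E|\sqrt NX_{ab}|^k\le C_k\quad(k\in\N).
\end{equation}
We use the standard bound $\|X\|\prec1$, which needs only the centering and the last condition. For $|z|\le1-c$, let $m=m(\eta)>0$ solve $m^{-1}=m+\eta+|z|^2/(m+\eta)$, and set $u=m/(m+\eta)\in(0,1)$. For $\eta\le1$, we have $m\asymp1$ and $m=\sqrt{1-|z|^2}+O(\eta)$. We quote the local law.

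\begin{proposition}[{\cite[Theorem 5.2]{AEK}, \cite[Theorem 3.1]{CES}}]\label{p:ll}
Let $Z=X-z$. The following hold, with constants depending only on $c$ and $(C_k)$.

\noindent(1) For fixed $\xi>0$ and $N^{-1+\xi}\le\eta\le1$, all entries of $P-m$, $Q-m$, and $R+\bar zu$ are $O_\prec((N\eta)^{-1/2})$.

\noindent(2) If the entries of $X$ are identically distributed, then
$|\av Q-m|+|\av R+\bar zu|\prec(N\eta)^{-1}$ for $N^{-1}\le\eta\le N$.
\end{proposition}

We integrate $\partial_\eta L=2\tr Q$ up to $\eta=N$, and use the monotonicity of $\eta\tr Q$ below $\eta=1/N$. Then (2) gives the logarithmic potential of the circular law:
\begin{equation}\label{e:logdet}
L=N(|z|^2-1)+O_\prec(1)\qquad(N^{-2}\le\eta\le N^{-1}).
\end{equation}
Matrices with another common variance are reduced to this case by scaling. If that variance is $N^{-1}(1+O(N^{-1}))$, all the statements above hold unchanged.

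\section{Main results}\label{s:3}

\subsection{Universality of unlabeled dynamics}

Let $x=(x(t))_{0\le t\le1}$ be a complex stochastic process, extended by $x(t)=x(1)$ for $t>1$. Let
\[
X^N(t)=N^{-1/2}\big(x_{ab}(t)\big)_{a,b=1}^N ,
\]
where the $x_{ab}$ are independent copies of $x$. We make the following assumptions.

\medskip\noindent
\As{A1} For all $s,t$, we have $\E x(t)=0$, $\E|x(t)|^2=1$, and $\E[x(s)x(t)]=0$. Furthermore, $\sup_t\E|x(t)|^k<\infty$ for each $k\in\N$.

\smallskip\noindent
\As{A2} There exists $\kappa\in(0,1]$ such that the following hold as $h\downarrow0$, uniformly for times in $[0,h]$.
\begin{itemize}
\item[(1)] $\E[x(s)\overline{x(t)}]=1-\frac12|t-s|+O(h^{1+\kappa})$.
\item[(2)] Each mixed moment of order three or four of the variables $x(t_i)$, $\overline{x(t_i)}$ differs by $O(h)$ from its value when all $t_i=0$.
\end{itemize}

\noindent
Condition \As{A1} places the matrix in the complex symmetry class, and \As{A2}\,(1) fixes the unit of time. We assume neither stationarity, nor the Markov property, nor the existence of a density.

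Let $z=z_N\in\C$ satisfy $\sup_N|z_N|<1$, and set $\gamma=1-|z|^2$. Let $\lambda_i(t)$ be the eigenvalues of $X^N(t)$, and set
\[
\Xi^N(\tau)=\sum_{i=1}^N\delta_{W^{N,i}(\tau)},\qquad
W^{N,i}(\tau)=\sqrt N\Big(\lambda_i\Big(\frac{\tau}{\gamma N}\Big)-z\Big).
\]
We show in Section~\ref{s:4} that the limit in \eqref{e:f} exists locally uniformly in probability, and that $\Xi$ is a continuous $\mathfrak S$-valued process.

\begin{theorem}\label{t:1}
Assume \As{A1} and \As{A2}. Then $\Xi^N$ converges to $\Xi$ in finite-dimensional distributions.
\end{theorem}

For convergence in path space, we add a condition on the paths.

\medskip\noindent
\As{A3} In some filtration, $x(t)=x(0)+\int_0^t\mathsf b(s)\,ds+M(t)$, where $M$ is a continuous martingale with $M(0)=0$ and $d\av{M,\overline M}=\mathsf a(t)\,dt$. Furthermore, $\sup_t\E[|\mathsf b(t)|^k+\mathsf a(t)^k]<\infty$ for each $k\in\N$.

\begin{theorem}\label{t:2}
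Assume \As{A1}--\As{A3}. Then $\Xi^N$ converges to $\Xi$ in law in $C([0,\infty);\mathfrak S)$.
\end{theorem}

\subsection{The limit process and universality of labeled dynamics}

\begin{theorem}\label{t:3}
(1) The process $\Xi$ is stationary and reversible. Its law is invariant under translations and rotations of $\C$, and each $\Xi(\tau)$ has law $\mu_{\rm gin}$.

\noindent(2) Almost surely, $\Xi(\tau)=\sum_{i\in\N}\delta_{W^i(\tau)}$ for all $\tau\ge0$, where the $W^i$ are continuous paths on $[0,\infty)$ that never collide. We label them so that $|W^1(0)|<|W^2(0)|<\cdots$. Each $W^i$ is a conformal local martingale.

\noindent(3) For each $\tau>0$, the configurations $\Xi(0)$ and $\Xi(\tau)$ almost surely have no common point.
\end{theorem}

Under \As{A3}, we enumerate the eigenvalues continuously in $t$, in such a way that $|W^{N,i}(0)|$ is non-decreasing in $i$. Any measurable enumeration with these properties may be used.

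\begin{theorem}\label{t:4}
Assume \As{A1}--\As{A3}. Then, for each $n\in\N$,
\[
\lim_{N\to\infty}(W^{N,1},\dots,W^{N,n})=(W^1,\dots,W^n)\quad\text{in law in }C([0,\infty);\C^n).
\]
\end{theorem}

\begin{remark}
Theorem~\ref{t:3}\,(3) shows that every particle moves on the chosen time scale. By (2), the particles have no drift, unlike those of \eqref{e:ibm}.
\end{remark}

\section{Construction of the limit process}\label{s:4}

Let $\ell^2_+$ be the set of non-negative sequences in $\ell^2$. For finitely supported $a\in\ell^2_+$, we set
\[
f_a(w,\tau)=\det\big[\delta_{ij}+a_i(B_{ij}(\tau)-wY_{ij})\big]
=\sum_{I}a_I\det\big(B(\tau)-wY\big)_{I,I}.
\]
Here $I$ runs over the finite subsets of $\N$, and $a_I=\prod_{i\in I}a_i$. Let $\mathcal F_\tau$ be generated by $Y$ and by $B$ up to time $\tau$. When $a$ is random, it is independent of $(B,Y)$ and is included in $\mathcal F_0$.

\begin{lemma}\label{l:cont}
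For each compact $K\subset\C\times[0,\infty)$, the map $a\mapsto f_a$ extends to a continuous map from $\ell^2_+$ to $L^2(\Omega;C(K))$. The function $f_a$ is entire in $w$ and is a conformal martingale in $\tau$.
\end{lemma}

\begin{proof}
Let $\theta=\tau+|w|^2$. The law of $B(\tau)-wY$ is unchanged when a row is multiplied by a phase, so distinct principal minors are orthogonal. A minor of size $k$ has second moment $k!\,\theta^k$. Hence
\[
\E\big[f_a(w,\tau)\overline{f_{a'}(w,\tau)}\big]=\sum_I|I|!\,\theta^{|I|}a_Ia'_I=\int_0^\infty e^{-y}\prod_i(1+\theta ya_ia_i')\,dy .
\]
In a neighborhood of any point of $\ell^2_+\times\ell^2_+$, there is $k$ such that $\theta\sum_{i>k}a_ia_i'\le1/2$. The integrand is then at most $(1+Cy)^ke^{-y/2}$, so the integral is finite and continuous in $(a,a')$. Moreover, $\E|f_a-f_{a'}|^2=\sum_I|I|!\,\theta^{|I|}(a_I-a_I')^2$ increases with $\theta$.

For finitely supported $a$, $f_a$ is a holomorphic polynomial in $w$ and $B(\tau)$, and hence a conformal martingale. Doob's inequality in $\tau$ and the sub-mean value inequality in $w$ now give the lemma.
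\end{proof}

In particular, \eqref{e:f} is well defined, with $f=f_a$ for $a_i=1/d_i$.

\begin{lemma}\label{l:zeros}
Let $a\in\ell_+^2$ have positive coordinates, and let $f=f_a$. Each of the following holds almost surely.

\noindent(1) For all $\tau\ge0$, $f(0,\tau)\ne0$ and all zeros of $f(\cdot,\tau)$ are simple.

\noindent(2) Each zero of $f(\cdot,0)$ extends to a continuous path of zeros on $[0,\infty)$. This path is a conformal local martingale.

\noindent(3) For fixed $\tau>0$, $f(\cdot,0)$ and $f(\cdot,\tau)$ have no common zero.
\end{lemma}

\begin{proof}
The conformal martingale $f(0,\cdot)$ starts at $1$, so it never vanishes. By Hurwitz's theorem, the zero set is therefore continuous in $\tau$.

Let $f^{(k)}$ be obtained from $f$ by setting $a_1,\dots,a_k$ to zero. By Lemma~\ref{l:cont}, $f^{(k)}\to1$ locally uniformly, almost surely along a subsequence. We have
\begin{equation}\label{e:affine}
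f^{(k-1)}(w,\tau)=A_k(w,\tau)+a_k\big(B_{kk}(\tau)-wY_{kk}\big)f^{(k)}(w,\tau),
\end{equation}
where $A_k$ and $f^{(k)}$ do not involve $B_{kk}$ or $Y_{kk}$. Let $W$ be a zero of $f(\cdot,0)$. It is independent of $B$. Conditioning on everything except $B_{kk}$, we see that $f^{(k-1)}(W,\tau)=0$ almost surely implies $f^{(k)}(W,\tau)=0$. Since $f^{(k)}\to1$, this proves (3).

Next, let $A$ and $A'\not\equiv0$ be entire functions. For all but countably many $y$, every multiple zero of $A+yA'$ is a multiple zero of $A'$. Indeed, a multiple zero outside $\{A'=0\}$ forces $-y$ to be a critical value of $A/A'$, and a simple zero of $A'$ is a multiple zero of $A+yA'$ for at most one $y$. We apply this to \eqref{e:affine} with $y=Y_{kk}$, at a fixed time $\tau\ge0$. A multiple zero $w\ne0$ of $f(\cdot,\tau)$ is then almost surely a zero of every $f^{(k)}(\cdot,\tau)$, which is impossible. Thus the zeros are simple at all rational times.

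Let $\sigma$ be a finite stopping time, $O$ a disk, and $n\in\N$. On the event $\min_{\partial O}|f(\cdot,\sigma)|>1/n$, let $\sigma'$ be the first time after $\sigma$ at which this minimum equals $1/n$. On $[\sigma,\sigma']$, the number of zeros in $O$ is constant. Any symmetric polynomial $\mathsf p$ of these zeros is a polynomial in the integrals $\oint_{\partial O}w^j\,\partial_wf/f\,dw$. If $a$ is truncated, $\mathsf p$ is a holomorphic function of finitely many complex Brownian motions, and is therefore a bounded martingale on the corresponding interval, given the number of zeros. This property passes to the limit by Lemma~\ref{l:cont}. It also applies to $\mathsf p^2$, so $\mathsf p$ is conformal.

Take $\sigma$ rational and let $\mathsf p$ be the discriminant. It does not vanish at time $\sigma$, and so it does not vanish on $[\sigma,\sigma']$. Countably many choices of $(\sigma,O,n)$ cover every possible collision, and (1) follows. Each zero can now be followed continuously until it leaves every compact set. Taking successive disks that contain only this zero, we see that its path is a conformal local martingale up to its lifetime. Such a path cannot tend to infinity, which proves (2).
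\end{proof}

\section{Resolvent estimates}\label{s:5}

We fix $r,T>0$. The parameter $\ve\ge0$ is small, and $C$ in an exponent denotes an absolute constant. Let $X$ satisfy \eqref{e:iid}, and let $B,Y$ now denote the $N\times N$ corners of the arrays above, independent of $X$. For $\alpha\in[0,1]$ and an index
\[
p=(w_p,\tau_p,\eta_p),\qquad |w_p|\le r,\quad 0\le\tau_p\le T,\quad N^{-1-\ve}\le\eta_p\le1,
\]
we set $Z=X-z$, $\zeta_p=w_p/\sqrt N$, and
\begin{equation}\label{e:model}
Z_p=Z-\alpha\zeta_p+\Gamma_p,\qquad
\Gamma_p=\frac{B(\tau_p)-\sqrt{1-\alpha^2}\,w_pY}{N\sqrt\gamma}.
\end{equation}
For $\alpha=1$, the variable $w$ shifts the spectral parameter. For $\alpha=0$, it multiplies a Gaussian matrix. We write $P_p,Q_p,R_p,G_p,L_p$ for the objects associated with $(Z_p,\eta_p)$. Note that $\|Z_p-Z\|\prec N^{-1/2}$, and that Proposition~\ref{p:ll} applies to $X+\Gamma_p$.

\subsection{Entries of the resolvent}

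Let $\mathcal U$ be the set of vectors in $\C^{2N}$ of the form $(v,0)$ or $(0,v)$, where $v$ is a coordinate vector $e_b$ or a column $Xe_b$.

\begin{lemma}\label{l:entries}
For $\uu,\vv\in\mathcal U$,
\[
\uu^*G_p\vv\prec N^\ve,\qquad \|G_p\uu\|^2=\|G_p^*\uu\|^2\prec N^{1+2\ve},\qquad \tr|G_p|\prec N^{1+\ve}.
\]
The first two bounds remain true, simultaneously for all $\theta\in[0,1]$, if one entry of $X$ is multiplied by $\theta$.
\end{lemma}

\begin{proof}
It suffices to prove
\begin{equation}\label{e:im}
\uu^*\im G_p\,\uu\prec1\qquad\text{for }N^{-1+\xi}\le\eta_p\le1
\end{equation}
for every $\xi>0$. Indeed, \eqref{e:abs} and monotonicity then give $\uu^*|G_p|\uu\prec N^\ve$ in the whole range of $\eta_p$. The three bounds follow from the Cauchy--Schwarz inequality and $G_p^*G_p=\eta_p^{-1}\im G_p$. If one entry changes by $y=O_\prec(N^{-1/2})$, the resolvent identity gives $\Lambda'\le\Lambda+2|y|\Lambda\Lambda'$ for the old and new maxima of $|\uu^*G_p\vv|$. A column changes only by $y$ times a coordinate vector. This gives the last assertion.

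For coordinate vectors, \eqref{e:im} is Proposition~\ref{p:ll}\,(1); in particular, $\tr|G_p|\prec N$ in this range. Because $\|\Gamma_p\|^2\|G_p\|\prec1$, we may replace the column $Xe_b$ by $v=(X+\Gamma_p)e_b$. We omit the index $p$ from the blocks. Let $y=Z_pe_b=v-(z+\alpha\zeta_p)e_b$. Then $y^*Py\le\eta_p$, and so $v^*Pv\prec1$.

It remains to bound $v^*Qv$. Let $P',Q',R'$ be defined from $Z_p$ with column $b$ deleted, and padded with zeros. They are independent of $v$. Block inversion gives
\[
Q=Q'+Q_{bb}(e_b-R'y)(e_b-R'y)^*,\qquad P'=P+Q_{bb}^{-1}R^*e_be_b^*R .
\]
By Proposition~\ref{p:ll}\,(1), $Q_{bb}$, $Q_{bb}^{-1}$, and hence $P'_{bb}$ are $O_\prec(1)$. For a vector $v'$ independent of $v$, we have $v^*v'\prec N^{-1/2}\|v'\|$. By interlacing, the trace norms of $Q'$ and $R'$ are at most $\tr\hat Q\prec N$. Expanding in singular vectors, we get $v^*Q'v\prec1$ and $v^*R'v\prec1$. Finally,
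\[
|v^*R'e_b|^2\prec N^{-1}\|R'e_b\|^2\le (N\eta_p)^{-1}P'_{bb}\prec1 .
\]
Hence $v^*Qv\prec1$.
\end{proof}

\subsection{Approximate integration by parts}

From now on, the entries of $X$ are identically distributed. We write $\partial_{ab}=\partial/\partial X_{ab}$ for the Wirtinger derivative.

\begin{definition}
A smooth matrix-valued function $V=V(X,B,Y)$ is \emph{regular of size $\Lambda$} if the following hold.

\noindent(1) $V(JXJ,JBJ,JYJ)=JV(X,B,Y)J$ for every diagonal matrix $J$ with entries $\pm1$.

\noindent(2) The entries of $V$, and their derivatives up to order five in the entries of $X$ and $\overline X$, are $O_\prec(\Lambda)$ and have polynomially bounded moments. This remains true, simultaneously for $\theta\in[0,1]$, if we change the signs of a deterministic set of entries of $X$ and multiply one entry by $\theta$.
\end{definition}

\begin{lemma}\label{l:ibp}
If $V$ is regular of size $\Lambda$, then
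\[
\E\tr(X^*V)=\frac1N\,\E\sum_{a,b}\partial_{ab}V_{ab}+O_\prec(\Lambda).
\]
\end{lemma}

\begin{proof}
By the cumulant expansion and $\E X_{ab}^2=0$,
\[
\E[\overline{X_{ab}}V_{ab}]=N^{-1}\E\,\partial_{ab}V_{ab}+N^{-3/2}\,\E\,V''_{ab}+O_\prec(N^{-2}\Lambda).
\]
Here $V''_{ab}$ is a linear combination, with bounded deterministic coefficients, of the second derivatives of $V_{ab}$ in $X_{ab}$ and $\overline{X_{ab}}$. The remainders, and the terms $V''_{aa}$, contribute $O_\prec(\Lambda)$ in total. It remains to prove $\E V''_{ab}=O_\prec(N^{-1/2}\Lambda)$ for $a\ne b$.

Let $J$ have the entry $-1$ at position $a$ only. Conjugation by $J$ changes the signs of both $V_{ab}$ and $X_{ab}$, and so changes the sign of $V''_{ab}$. It preserves the law of $(B,Y)$. Hence
\[
\E V''_{ab}(JXJ,B,Y)=-\E V''_{ab}(X,B,Y).
\]
On the other hand, we can pass from $X$ to $JXJ$ by changing the signs of $2(N-1)$ entries, one at a time. A change of sign preserves the moments of order one and two. By Taylor's formula, each step changes the expectation by $O_\prec(N^{-3/2}\Lambda)$. The two expectations thus differ by $O_\prec(N^{-1/2}\Lambda)$, which proves the claim.
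\end{proof}

The use of the parity of an index is related to the method of unmatched indices in \cite{SX}.

\subsection{Left and right singular vectors}

The next lemma says that left and right singular vectors are almost orthogonal. For a single matrix, estimates of this kind are proved in \cite{CEHS}. We need a version for two different matrices, but only in expectation.

\begin{lemma}\label{l:overlap}
Let $\ve>0$ and $\rho_p=\tr R_p+N\bar z$. Then, for $\eta_p,\eta_q\le N^{-1}$,
\[
\E|\tr(R_pR_q)|\le N^{1+C\ve},\qquad \E|\rho_p|^2\le N^{4/3+C\ve}.
\]
\end{lemma}

\begin{proof}
Let $\vartheta=\vartheta_{pq}=\tr(\hat P_p\hat Q_q)$. We first show that
\begin{equation}\label{e:theta}
\E\,\vartheta_{pq}\le N^{1+3\ve}.
\end{equation}
Fix a small $\xi>0$ and take, for the moment, $\eta_p,\eta_q\in[N^{-1+\xi},1]$. We write $P=P_p$ and $Q=Q_q$. By \eqref{e:abs}, the Cauchy--Schwarz inequality, and Lemma~\ref{l:entries} with $\ve=0$,
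\begin{equation}\label{e:cs}
|\tr(QR_p)|\le\big(\tr(Q\hat Q_p)\big)^{1/2}\vartheta^{1/2}\prec N\vartheta^{1/2},\qquad
|\tr(PR_q)|\prec N\vartheta^{1/2}.
\end{equation}

The matrices $QP$ and $PQZ$ are regular of size $N$. Indeed, each term of a derivative of an entry is a product of factors $\uu^*G\vv$ and of one factor bounded by $\|G_p\uu\|\,\|G_q\vv\|$. Lemma~\ref{l:ibp} and \eqref{e:diff} give
\begin{align}
\E\tr(X^*QP)&=-\E\big[(\av{R_p}+\av{R_q})\tr(PQ)\big]+O_\prec(N),\label{e:loop1}\\
\E\tr(X^*PQZ)&=\E\big[\tr(PQ)-\av P\tr(QZR_p)-\av{QZ}\tr(PR_q)\big]+O_\prec(N).\label{e:loop2}
\end{align}
We call a term negligible if its expectation is $O_\prec(N+(N\E\vartheta)^{1/2})$. By \eqref{e:alg},
\[
\tr(QZR_p)=\tr\big(Q(1-\eta_pP)\big)+\alpha\zeta_p\tr(QR_p)-\tr(Q\Gamma_pR_p).
\]
After multiplication by $\av P$, the first two terms are negligible by $0\le\eta_pP\le1$ and \eqref{e:cs}. For the third, we use Gaussian integration by parts. The covariances of the entries of $\Gamma_p,\Gamma_q$ are $O(N^{-2})$, and there are $N^2$ derivatives of size $O_\prec(N)$, so this term is also negligible. Next, $\av{QZ}=\eta_q\av{R_q^*}+O_\prec(N^{-1/2})$ and $\eta_q|\tr(PR_q)|\le\tr P$. Together with \eqref{e:cs}, this shows that $\av{QZ}\tr(PR_q)$ is negligible.

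On the left-hand side of \eqref{e:loop2}, we write $X^*=Z^*+\bar z$. Since $Z^*P=\eta_pR_p-(Z_p-Z)^*P$,
\[
|\tr(Z^*PQZ)|\le\|Z\|\tr Q+\|Z\|\,\|Z_p-Z\|\,(\|Q\|\tr P)^{1/2}\vartheta^{1/2}\prec N+(N\vartheta)^{1/2}.
\]
Thus, up to negligible terms,
\[
\E\tr(PQ)=\bar z\,\E\tr(PQZ)=\bar z\,\overline{\E\tr(X^*QP)}-|z|^2\,\E\tr(PQ).
\]
We insert \eqref{e:loop1} and use Proposition~\ref{p:ll}\,(2) and $\tr(PQ)\ge0$. This gives
\[
\Big(1-|z|^2\big(u(\eta_p)+u(\eta_q)-1\big)-o(1)\Big)\,\E\tr(PQ)\prec N+(N\E\vartheta)^{1/2}.
\]
The coefficient on the left is at least $\gamma/2$. Let $\Theta$ be the supremum of $\E\tr(PQ)$ over $\eta_p,\eta_q\in[N^{-1+\xi},1]$. By \eqref{e:abs}, $\E\vartheta\prec N+\Theta$. Hence $\Theta\prec N+(N\Theta)^{1/2}$, so that $\Theta\prec N$ and $\E\vartheta\prec N$. The monotonicity of $\eta|G|$ now yields \eqref{e:theta} down to $\eta=N^{-1-\ve}$.

By \eqref{e:abs}, $|\tr(R_pR_q)|\le(\vartheta_{pq}\vartheta_{qp})^{1/2}$, which gives the first claim. For the second, let $\eta'=N^{-2/3}$, and let $R',Q'$ be associated with $(Z_p,\eta')$. With the singular value decomposition $Z_p=\sum_i\sigma_iu_iv_i^*$,
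\[
|\tr R_p-\tr R'|\le\sum_i\frac{|u_i^*v_i|}{(\sigma_i^2+\eta_p^2)^{1/2}}\cdot\frac{\eta'^2}{\sigma_i^2+\eta'^2}
\le\big(\vartheta_{pp}\,\eta'\tr Q'\big)^{1/2}\prec\big(N^{1/3}\vartheta_{pp}\big)^{1/2}.
\]
Proposition~\ref{p:ll}\,(2) gives $\tr R'=-N\bar z+O_\prec(N^{2/3})$. The second claim follows from \eqref{e:theta}.
\end{proof}

\section{Replacement of the spectral parameter}\label{s:6}

\begin{definition}\label{d:adm}
An \emph{admissible statistic} is $U=\int L_p\,\mathsf m(dp)$. Here $\mathsf m$ is a deterministic real signed measure of total variation at most $N^\ve$, supported on indices with $\eta_p\le N^{-1}$ and a single value of $\tau_p$, such that
\begin{equation}\label{e:harm}
\int w_p\,\mathsf m(dp)=\int w_p^2\,\mathsf m(dp)=0 .
\end{equation}
An \emph{admissible observable} is $\Phi=F(U_1,\dots,U_n)$. Here $n\le N^\ve$, the $U_j$ are admissible statistics, and $F\colon\R^n\to\R$ and its partial derivatives up to order six are bounded by $N^\ve$.
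\end{definition}

We write $\Phi_\alpha$ for the observable evaluated on the matrices \eqref{e:model}. The following proposition is the main step of the paper.

\begin{proposition}\label{p:key}
For every admissible observable, $|\E\Phi_1-\E\Phi_0|\le N^{-1/6+C\ve}$.
\end{proposition}

\begin{proof}
We use the abbreviations
\[
\sum_pF_ph_p=\sum_j\partial_jF\int h_p\,\mathsf m_j(dp),\qquad
\sum_{p,q}F_{pq}h_{pq}=\sum_{j,k}\partial_j\partial_kF\iint h_{pq}\,\mathsf m_j(dp)\mathsf m_k(dq).
\]
By \eqref{e:harm}, $\sum_pF_p\zeta_p=\sum_pF_p\zeta_p^2=0$. We write $\approx$ between random variables whose expectations differ by $O(N^{-1/6+C\ve})$, uniformly in $\alpha$. We set
\begin{gather*}
H=\sum_pF_p\zeta_pR_p,\qquad S=H-H^*,\qquad \mathcal A=\re\tr H,\\
\mathcal D=\frac1N\Big(\sum_pF_p|\zeta_p|^2\tr P_p\tr Q_p+\sum_{p,q}F_{pq}\zeta_p\bar\zeta_q\tr(R_pR_q^*)\Big).
\end{gather*}
The variable $\mathcal D$ is real. Gaussian integration by parts in $Y$ and \eqref{e:diff} give
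\[
\frac d{d\alpha}\E\Phi_\alpha=-2\,\E\mathcal A-\frac{2\alpha}\gamma\,\E\mathcal D .
\]
It therefore suffices to prove
\begin{equation}\label{e:stein}
\gamma\mathcal A+\alpha\mathcal D\approx0 .
\end{equation}
We compute $\re\tr(X^*SZ)$ in two ways. By Lemma~\ref{l:entries}, $H$ and $SZ$ are regular of size $N^{-1/2+C\ve}$.

\emph{First computation.} By Lemma~\ref{l:ibp} and \eqref{e:diff},
\[
\tr(X^*H)\approx-\frac1N\sum_pF_p\zeta_p(\tr R_p)^2+\frac1N\sum_{p,q}F_{pq}\zeta_p\tr(R_pR_q).
\]
We have $N^{-1}(\tr R_p)^2=N\bar z^2-2\bar z\rho_p+N^{-1}\rho_p^2$ and $\tr H=\sum_pF_p\zeta_p\rho_p$. The constant term cancels, and Lemma~\ref{l:overlap} yields
\begin{equation}\label{e:XH}
\tr(X^*H)\approx2\bar z\tr H .
\end{equation}
Next, \eqref{e:alg} gives
\[
\tr(HZ)=\sum_pF_p\zeta_p\big(N-\eta_p\tr Q_p+\alpha\zeta_p(\rho_p-N\bar z)-\tr(R_p\Gamma_p)\big).
\]
The two terms containing the factor $N$ vanish. We have $\eta_p\tr Q_p\prec N^\ve$, and $\rho_p$ is controlled by Lemma~\ref{l:overlap}. The term with $\Gamma_p$ has expectation $O(N^{-1/2+C\ve})$ by Gaussian integration by parts, because the covariances are $O(N^{-2})$. Hence $\tr(HZ)\approx0$. Since $S$ is skew-Hermitian, $\re\tr(Z^*SZ)=0$. Using \eqref{e:XH}, we obtain
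\begin{equation}\label{e:first}
\begin{aligned}
\re\tr(X^*SZ)&=\re\big(\bar z\tr(SZ)\big)\\
&=\re\big(\bar z\tr(HZ)\big)-\re\big(z\tr(X^*H)\big)+|z|^2\mathcal A\approx-|z|^2\mathcal A .
\end{aligned}
\end{equation}

\emph{Second computation.} By Lemma~\ref{l:ibp} and $\re\tr S=0$,
\[
\re\tr(X^*SZ)\approx\frac1N\re\sum_{a,b,c}Z_{cb}\,\partial_{ab}S_{ac}.
\]
Only finitely many times occur. Thus every $\Gamma_p$ is a linear combination of a common finite family of independent standard Gaussian matrices $Y^{(k)}$. For each of them, exact integration by parts gives
\[
\E\re\sum_{a,b,c}Y^{(k)}_{cb}\frac{\partial S_{ac}}{\partial Y^{(k)}_{ab}}=\E\re\tr(Y^{(k)*}SY^{(k)})=0 .
\]
Let $D_{ac}=\sum_b\big(Z_{cb}\partial_{ab}+\sum_kY^{(k)}_{cb}\,\partial/\partial Y^{(k)}_{ab}\big)$. We then have
\begin{equation}\label{e:second}
\re\tr(X^*SZ)\approx\frac1N\re\sum_{a,c}D_{ac}S_{ac}.
\end{equation}
The derivation $D_{ac}$ satisfies $D_{ac}Z_p=e_ae_c^*(Z_p+\alpha\zeta_p)$ and $D_{ac}Z_p^*=0$. Hence, by \eqref{e:alg} and \eqref{e:diff},
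\begin{align*}
\sum_{a,c}D_{ac}(R_p)_{ac}&=-\tr R_p\,\big(N-\eta_p\tr P_p+\alpha\zeta_p\tr R_p\big),\\
\sum_{a,c}D_{ac}(R_p^*)_{ac}&=\tr P_p\,\big(\eta_p\overline{\tr R_p}+\alpha\zeta_p\tr Q_p\big),\\
D_{ac}L_q&=\big(1-\eta_qP_q+\alpha\zeta_qR_q\big)_{ca}.
\end{align*}
We insert these into $S=\sum_pF_p(\zeta_pR_p-\bar\zeta_pR_p^*)$ and take the real part. The terms containing $\eta_p\tr P_p$ cancel. The Hermitian matrix $1-\eta_qP_q$ does not contribute, because it is paired with the skew-Hermitian matrix $\zeta_pR_p-\bar\zeta_pR_p^*$. What remains is the exact identity
\[
\frac1N\re\sum_{a,c}D_{ac}S_{ac}
=-\mathcal A-\alpha\mathcal D
-\alpha\re\sum_pF_pw_p^2\av{R_p}^2+\frac\alpha{N^2}\re\sum_{p,q}F_{pq}w_pw_q\tr(R_pR_q).
\]
We have $\av{R_p}=-\bar z+\rho_p/N$. Thus the last two terms are $\approx0$ by \eqref{e:harm} and Lemma~\ref{l:overlap}. Comparing \eqref{e:first} with \eqref{e:second}, we find $-|z|^2\mathcal A\approx-\mathcal A-\alpha\mathcal D$. This is \eqref{e:stein}.
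\end{proof}

We next connect the model $\alpha=1$ with the given matrix process. From now on, $X$ is the matrix
\begin{equation}\label{e:div}
X=\sqrt{1-s}\,X^N(0)+\sqrt{s/N}\,Y',\qquad s=N^{-3/4},
\end{equation}
where $Y'$ is a further independent standard Gaussian matrix. We write $\Phi_*$ for an observable evaluated on the matrices
\begin{equation}\label{e:orig}
Z_p=\sqrt{1+t_p}\,X^N(t_p)-z-\zeta_p,\qquad t_p=\tau_p/(\gamma N).
\end{equation}

\begin{proposition}\label{p:lind}
Assume \As{A1} and \As{A2}. For every admissible observable,
\[
|\E\Phi_*-\E\Phi_1|\le N^{C\ve}(N^{-\kappa}+N^{-1/4}).
\]
\end{proposition}

\begin{proof}
Up to the factor $N^{-1/2}$, the entry processes in the two models are
\[
y(t)=\sqrt{1+t}\,x(t),\qquad y'(t)=\sqrt{1-s}\,x(0)+\sqrt s\,Y'_{11}+\beta(t),
\]
where $\beta$ is an independent standard complex Brownian motion. Both are centered, have variance $1+t$, and have vanishing covariances without conjugation. For $t,t'=O(1/N)$, \As{A2} gives
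\[
\E[y(t)\overline{y(t')}]=1+\min(t,t')+O(N^{-1-\kappa})=\E[y'(t)\overline{y'(t')}]+O(N^{-1-\kappa}).
\]
Their mixed moments of order three and four differ by $O(s)$.

We exchange the $N^2$ entry processes one at a time. At each step, we expand $\Phi$ to fourth order around zero in the at most $N^\ve$ values of that process which occur. At each time, the intermediate matrices have independent entries with a common variance. Hence Lemma~\ref{l:entries}, with $\Gamma_p=0$, bounds all derivatives of $\Phi$ up to order five by $O_\prec(N^{C\ve})$. The total error is at most
\[
N^{2+C\ve}\big(N^{-1}N^{-1-\kappa}+N^{-3/2}s+N^{-5/2}\big),
\]
as claimed.
\end{proof}

\section{The smallest singular values}\label{s:7}

Let $\sigma_1\le\dots\le\sigma_N$ be the singular values of $X-z$, with $X$ as in \eqref{e:div}. Set $a^N_j=(N\sqrt\gamma\,\sigma_j)^{-1}$ for $j\le N$, and $a_j^N=0$ for $j>N$. Universality of the smallest singular values is known in several settings \cite{TV10,CL}. We need convergence in $\ell^2$, and give a direct proof by the method of \cite{Jo,BP}.

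\begin{proposition}\label{p:hard}
The sequence $a^N$ converges in law in $\ell^2$ to $(1/d_j)_{j\in\N}$.
\end{proposition}

\begin{proof}
We condition on $A=\sqrt{1-s}\,X^N(0)-z$. Let $x_j=(N/s)\sigma_j^2$, and let $\nu_j$ be the eigenvalues of $(N/s)A^*A$. Suppose first that the $\nu_j$ are distinct. The joint density of the $x_j$ is then proportional to
\[
\prod_{i<j}(x_j-x_i)\,\det[\pi_j(x_i)],\qquad \pi_j(x)=e^{-x-\nu_j}I_0(2\sqrt{x\nu_j});
\]
see \cite{BP}. For a polynomial $\ell$, let $\ell^\sharp(x)=e^x\int_0^\infty e^{-y}J_0(2\sqrt{xy})\ell(y)\,dy$. This map sends $y^n$ to $n!$ times the $n$th Laguerre polynomial. The generating function of these polynomials then gives $\int_0^\infty\ell^\sharp\pi_j\,dx=\ell(-\nu_j)$. Hence the $x_j$ form a determinantal field with kernel $\sum_j\ell_j^\sharp(x)\pi_j(x')$, where $(\ell_j)$ is the Lagrange basis for the nodes $-\nu_j$.

Let $\psi(v)=-v+\sum_j\log(v+\nu_j)$. Given $y_*\in(0,N]$, let $\mathcal C$ be the positively oriented contour consisting of the segment $y_*+i[-2N,2N]$ and two horizontal half-lines going to the left. We apply the residue formula for Lagrange interpolation to the entire function $e^vJ_0(2\sqrt{x'v})$. After we remove the factor $e^{x-x'}$, the kernel becomes
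\begin{equation}\label{e:kernel}
\begin{aligned}
K(x,x')={}&\int_0^{y_*}J_0(2\sqrt{xy})J_0(2\sqrt{x'y})\,dy\\
&+\frac1{2\pi i}\int_0^\infty dy\int_{\mathcal C}dv\,J_0(2\sqrt{xy})J_0(2\sqrt{x'v})\frac{e^{\psi(y)-\psi(v)}}{y-v}.
\end{aligned}
\end{equation}
By continuity, this also holds when some $\nu_j$ coincide.

We apply Proposition~\ref{p:ll}\,(2) to $A$ with $\eta=\sqrt{sy/N}$. With probability tending to one,
\begin{equation}\label{e:count}
\sum_j\frac1{y+\nu_j}=(1+o(1))\sqrt{\gamma Ns/y}\qquad\text{uniformly for }N^{1/8}\le y\le8N .
\end{equation}
We work on this event and choose $y_*$ so that $\psi'(y_*)=0$. Then $y_*=(1+o(1))\gamma Ns\asymp N^{1/4}$. Subtracting \eqref{e:count} at $4y$ from \eqref{e:count} at $y$, we obtain
\[
\sum_j(y+\nu_j)^{-2}\ge c\,y_*^{1/2}y^{-3/2}\qquad(y_*\le y\le2N).
\]
Since $\psi$ is concave on $(0,\infty)$ and $|\psi''|$ decreases, it follows that
\[
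\psi(y)-\psi(y_*)\le-c\min\big\{(y-y_*)^2/y_*,\,|y-y_*|\big\}\qquad(y>0).
\]
On the vertical segment, it follows that
\[
\re\psi(y_*+it)-\psi(y_*)=\frac12\sum_j\log\Big(1+\frac{t^2}{(y_*+\nu_j)^2}\Big)\ge c\min\big\{t^2/y_*,\sqrt{y_*|t|}\big\}.
\]
On the half-lines, $\sum_j|v+\nu_j|^{-1}\le1/2$, so $\re\psi$ increases at rate at least $1/2$ towards the left.

Suppose that $0\le x,x'\le y_*^{-1/2}$. We have $|J_0(2\sqrt{xy})|\le1$ and $|J_0(2\sqrt{x'v})|\le\exp(2y_*^{-1/4}|\im\sqrt v|)$. On the segment, $|\im\sqrt v|\le\min\{|t|/\sqrt{y_*},\sqrt{|t|}\}$, and on the half-lines $|\im\sqrt v|\le|v|^{1/2}$. The growth of the Bessel function is thus absorbed by half of the decay obtained above. The numerator in \eqref{e:kernel} is therefore bounded by a product of bounded functions of $y$ and of $v$, each with integral $O(\sqrt{y_*})$. Splitting the domain at $|y-v|=\sqrt{y_*}$, we see that the double integral is $O(\sqrt{y_*})$. Hence
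\begin{equation}\label{e:kconv}
y_*^{-1}K(x/y_*,x'/y_*)=\mathcal K(x,x')+O(y_*^{-1/2})\qquad(0\le x,x'\le y_*^{1/2}).
\end{equation}

The points $\hat x_j=y_*x_j$ satisfy $\hat x_j=(1+o(1))(a^N_j)^{-2}$, uniformly in $j$. By \eqref{e:kconv}, each finite initial segment of $a^N$ converges in law to that of $(1/d_j)$. It remains to control the tail. For $M\ge1$, \eqref{e:kconv} shows that the conditional expectation of $\sum_j\hat x_j^{-1}1(M<\hat x_j\le y_*^{1/2})$ is at most $CM^{-1/2}+o(1)$. For the remaining points, we apply Proposition~\ref{p:ll} to $X-z$ with $\eta=N^{-15/16}$:
\[
\sum_j\hat x_j^{-1}1(\hat x_j>y_*^{1/2})\le CN^{-2}\eta^{-1}\tr Q\prec N^{-1/16}.
\]
This completes the proof.
\end{proof}

\section{Proof of Theorems \ref{t:1}--\ref{t:4}}\label{s:8}

\noindent\emph{Proof of Theorems \ref{t:1} and \ref{t:2}.}
The factor $\sqrt{1+t_p}$ in \eqref{e:orig} moves the rescaled eigenvalues in any bounded set by $O(N^{-1/2})$. We may therefore redefine $\Xi^N$ with this factor included.

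Let $\varphi_1,\dots,\varphi_l$ be smooth real functions with compact support in the disk $O=\{|w|<r\}$. It suffices to prove the convergence of $(\av{\Xi^N(\cdot),\varphi_j})_{j\le l}$, at finitely many times for Theorem~\ref{t:1} and in $C([0,T];\R^l)$ for Theorem~\ref{t:2}. We fix $\ve>0$ so small that the errors in Propositions~\ref{p:key} and \ref{p:lind} tend to zero. Let $\delta=\ve/20$ and $\eta=N^{-1-\delta}$. We write $L(w,\tau,\eta)$ for $L_p$, and set
\begin{align*}
U_j(\tau)&=\frac1{4\pi}\int\Delta\varphi_j(w)\,L(w,\tau,\eta)\,d^2w\qquad(1\le j\le l),\\
U_0(\tau)&=N^{\delta/2}\int_O\big(L(w,\tau,2\eta)-L(w,\tau,\eta)\big)\,d^2w .
\end{align*}
These statistics are admissible. For $j\ge1$, \eqref{e:harm} holds because $w$ and $w^2$ are harmonic, and for $j=0$ it holds because the two terms cancel. With $\eta$ replaced by zero, $U_j$ is the sum of $\varphi_j$ over the zeros of $w\mapsto\det Z_p$. Let $\mathbf U=(U_0,\dots,U_l)$.

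\smallskip
\emph{Step 1: the model $\alpha=0$.}
The law of $(B,Y)$ is invariant under left and right multiplication by unitary matrices. We may thus replace $X-z$ by the diagonal matrix of its singular values. Then
\[
\det Z_p/\det(X-z)=f_N(w,\tau):=f_{a^N}(w,\tau).
\]
By Proposition~\ref{p:hard}, Lemma~\ref{l:cont}, and Skorokhod's representation, we may assume that $f_N\to f$ locally uniformly. The zeros of $f_N$ then converge to $\Xi$, uniformly for $\tau\le T$.

Let $\eta_0=(N\sqrt\gamma)^{-1}$, and let $e_k$ here denote the elementary symmetric polynomials of the eigenvalues. Expansion in minors gives
\[
\det(Z_p^*Z_p+4\eta^2)=\sum_{k=0}^N(2\eta)^{2k}e_{N-k}(Z_p^*Z_p),\qquad
\E'|\det(Z_p+\eta_0Y'')|^2=\sum_{k=0}^Nk!\,\eta_0^{2k}e_{N-k}(Z_p^*Z_p),
\]
where $\E'$ averages over an independent standard Gaussian matrix $Y''$. Adding $\eta_0Y''$ amounts to increasing $\tau$ by one. Set $g_N(w,\tau)=\E[|f_N(w,\tau+1)|^2\,|\,\mathcal F_\tau]$. Using $\log(1+y)\le\sqrt y$, we obtain
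\[
0\le L(w,\tau,2\eta)-L(w,\tau,0)\le\log\Big(1+4N^{-2\delta}\frac{g_N}{|f_N|^2}\Big)\le2N^{-\delta}\frac{g_N^{1/2}}{|f_N|}.
\]
The supremum of $g_N$ over $O\times[0,T]$ is tight. This follows from Lemma~\ref{l:cont}, the tightness of $a^N$ in $\ell^2$, and the maximal inequality for martingales. The variables $\sup_{\tau\le T}\int_O|f_N|^{-1}d^2w$ are also tight, because $f_N\to f$ and all zeros of $f$ are simple at all times. Consequently,
\begin{equation}\label{e:Uconv}
\mathbf U\longrightarrow\big(0,\av{\Xi,\varphi_1},\dots,\av{\Xi,\varphi_l}\big)\quad\text{in law in }C([0,T];\R^{l+1}).
\end{equation}

\smallskip
\emph{Step 2: transfer to the model \eqref{e:orig}.}
By Propositions~\ref{p:key} and \ref{p:lind}, the convergence \eqref{e:Uconv} holds for \eqref{e:orig} in finite-dimensional distributions.

Now assume \As{A3}. The process $\sqrt{1+t}\,x(t)$ also satisfies \As{A3}, and its drift is centered for almost every $t$ by \As{A1}. The matrix of drifts, normalized by $N^{-1/2}$, therefore has norm $O_\prec(1)$. We apply It\^o's formula in the time $t$ to $L$, with regularization $\eta$ or $2\eta$. By Lemma~\ref{l:entries}, the first-order drift is $O_\prec(\tr|G|)=O_\prec(N^{1+\delta})$. The second-order drift and the rate of the quadratic variation are both $O_\prec(N^{1+2\delta})$. Since $dt=d\tau/(\gamma N)$, the Burkholder--Davis--Gundy inequality gives
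\[
\big\|\mathbf U(\tau)-\mathbf U(\tau')\big\|_{L^k(\Omega)}\le C_kN^{3\delta}|\tau-\tau'|^{1/2}\qquad(k\ge2).
\]
By Kolmogorov's criterion, $\mathbf U$ differs from its piecewise linear interpolation on a grid of mesh $N^{-12\delta}$ by $O(N^{-\delta})$ in expected uniform norm.

Let $\Psi$ be a bounded Lipschitz function on $C([0,T];\R^{l+1})$. Applied to the interpolation, it is a function of $O(N^{12\delta})$ variables that is Lipschitz for the maximum norm. We convolve it with a product mollifier of width $1/\log N$. This changes it by $O(1/\log N)$ and produces an admissible observable. Propositions~\ref{p:key} and \ref{p:lind} now show that \eqref{e:Uconv} holds for \eqref{e:orig} in path space.

\smallskip
\emph{Step 3: removal of the regularization.}
For the model \eqref{e:orig}, we set
\[
h_{\eta'}(w)=L(w,\tau,\eta')-N(|z|^2-1)-2\sqrt N\re(\bar zw)\qquad(\eta'\ge0).
\]
By \eqref{e:logdet} and a union bound over a polynomially fine net, $\sup_{|w|\le4r}|h_\eta(w)|\le N^{\delta/8}$ with probability tending to one. This holds simultaneously at finitely many times. Under \As{A3}, it holds for all $\tau\le T$, because $X^N$ has a H\"older norm with polynomially bounded moments. By Step~2, we may also assume that $U_0(\tau)\le1$ at these times. The rest of the argument is deterministic.

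Let $O'$ be the set of $w\in O$ at which $Z_p$ has a singular value at most $\eta$. On $O'$, we have $L(w,\tau,2\eta)-L(w,\tau,\eta)\ge\log(5/2)$. Thus $O'$ has area at most $CN^{-\delta/2}$. Outside $O'$, comparing the contributions of each singular value gives
\[
0\le h_\eta-h_0\le L(w,\tau,2\eta)-L(w,\tau,\eta).
\]
In particular, $h_0\ge h_\eta-1$ at some point of $O$. The function $h_0$ is subharmonic and is at most $N^{\delta/8}$ on $\{|w|\le4r\}$. The Riesz representation and Harnack's inequality then give $\|h_0\|_{L^2(O)}\le CN^{\delta/8}$. Therefore
\[
\int_O|h_\eta-h_0|\,d^2w\le N^{-\delta/2}+CN^{\delta/8}N^{-\delta/4}\longrightarrow0 .
\]
It follows that $U_j(\tau)-\av{\Xi^N(\tau),\varphi_j}\to0$ in probability, uniformly over the times considered. Together with Step~2, this proves both theorems.
\qed

\medskip
\noindent\emph{Proof of Theorem \ref{t:3}.}
We apply Theorem~\ref{t:2} to the stationary Ornstein--Uhlenbeck process with $z=0$ (see Section~\ref{s:9}). Each $\Xi^N$ is stationary, reversible, and rotation invariant, and its one-time law converges to $\mu_{\rm gin}$ \cite{Gi}. Hence $\Xi$ has these properties, with one-time law $\mu_{\rm gin}$. Taking $z_N=w/\sqrt N$ instead translates $\Xi^N$ by $-w$ and changes time by a factor that tends to one. The limit is the same, and this proves translation invariance.

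By Lemma~\ref{l:zeros}, the points of $\Xi$ never collide, and each point of $\Xi(0)$ extends to a conformal local martingale on $[0,\infty)$. By reversibility, each point of $\Xi(\tau)$ at a rational time can be traced back to time zero. The zeros are simple, so each point at any other time can be followed to a nearby rational time. The paths that start at time zero therefore exhaust $\Xi$. The moduli of the points of $\Xi(0)$ are distinct, because $\mu_{\rm gin}$ has a two-point correlation function. This proves (2). Claim (3) is Lemma~\ref{l:zeros}\,(3).
\qed

\medskip
\noindent\emph{Proof of Theorem \ref{t:4}.}
By Theorem~\ref{t:2} and Skorokhod's representation, we may assume that $\Xi^N\to\Xi$ locally uniformly in time, almost surely. On $[0,T]$, each of $W^1,\dots,W^n$ stays at distance more than $3c$ from all other particles, for some random $c>0$. Let $0<c'<c$. For large $N$ and all $\tau\le T$, the disk of radius $2c$ around $W^i(\tau)$ contains exactly one point of $\Xi^N(\tau)$, and this point lies within $c'$ of $W^i(\tau)$. At time zero, this point is $W^{N,i}(0)$, because the limiting moduli are distinct. By continuity, it is $W^{N,i}(\tau)$ for all $\tau\le T$. Since $c'$ is arbitrary, the theorem follows.
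\qed

\section{Examples of dynamical universality}\label{s:9}

Let $\chi$ be a complex random variable with $\E\chi=\E\chi^2=0$, $\E|\chi|^2=1$, and all moments finite. For instance, $\chi$ may be uniform on $\{\pm1,\pm i\}$. We note that \As{A1} and \As{A3} imply \As{A2}\,(2). Indeed, we may expand the moment in the increments $x(t_i)-x(0)$. A term with one increment sees only the drift, and a term with two or more increments is $O(h)$ by H\"older's inequality.

\subsection{Ornstein--Uhlenbeck process and matrix Brownian motion}

Let $dx=d\beta-\frac12x\,dt$ and $x(0)=\chi$, where $\beta$ is an independent standard complex Brownian motion. Then $\E[x(s)\overline{x(t)}]=e^{-|t-s|/2}$, and \As{A1}--\As{A3} hold. Theorem~\ref{t:4} thus identifies the local limit of \eqref{e:ou}, both in equilibrium and from a non-Gaussian initial matrix.

The same is true for $x(t)=(1+t)^{-1/2}(\chi+\beta(t))$. The scalar factor does not affect the local limit. Hence Theorems~\ref{t:2} and \ref{t:4} also apply to an i.i.d.\ matrix plus a matrix Brownian motion.

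\subsection{Langevin dynamics of the entries}

Let $V$ be an even real polynomial of positive degree with positive leading coefficient. We scale it so that the probability measure proportional to $e^{-V(y)}dy$ has variance $1/2$. Let $\re x$ and $\im x$ be independent stationary solutions of
\[
dy=2^{-1/2}\,d\beta_0-\tfrac14V'(y)\,dt ,
\]
where $\beta_0$ is a real Brownian motion. Then \As{A1} and \As{A3} hold, and $\E|x(t)-x(s)|^2=|t-s|+O(|t-s|^{3/2})$. This gives \As{A2} with $\kappa=1/2$. The labeled eigenvalue dynamics therefore converge to $(W^i)_{i\in\N}$ for every such $V$, convex or not.

\subsection{Resampling of the entries}

Let $x(0)=\chi$, and replace $x$ by a fresh copy of $\chi$ at the times of a Poisson process of rate $1/2$. Then $\E[x(s)\overline{x(t)}]=e^{-|t-s|/2}$, and $x$ is constant on $[0,h]$ with probability $1-O(h)$. Hence \As{A1} and \As{A2} hold, and Theorem~\ref{t:1} applies. At microscopic time $\tau$, about $\tau N/(2\gamma)$ of the $N^2$ entries have been resampled. The local spectra before and after resampling converge jointly to $(\Xi(0),\Xi(\tau))$.

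\end{document}
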